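\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\far}{\mathrm{far}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Effective critical points of the four-dimensional Ising model with free boundary conditions}
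\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nearest-neighbour Ising model on boxes in $\ZZ^4$ with free boundary conditions, at inverse temperatures slightly above the
infinite-volume critical point. Let $b_L$ be the critical bubble diagram, truncated at the scale $L$ of the box. We show that when the
susceptibility has order $L^2\sqrt{b_L}$, the two-point function has a plateau shaped by the first Dirichlet eigenfunction, and every limit
law of the magnetisation is, up to scale, proportional to $\exp(-x^4/4+sx^2/2)$. We also show that every real $s$ occurs. This establishes, at
the upper critical dimension, the limit laws conjectured for free boundary conditions by Liu, Panis and Slade. No small parameter is needed.
\end{abstract}

\section{Introduction}
Finite-size scaling at and above the upper critical dimension is known to be sensitive to the choice of boundary conditions. On the
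torus, the critical Ising magnetisation is predicted to obey the quartic law of the Curie-Weiss model~\cite{BZ}. On a box with free boundary
conditions it is instead Gaussian at the infinite-volume critical point $\beta_c$; see~\cite{CJN} for $d>4$, and~\cite{AD} for Gaussianity on
$\ZZ^4$. It has long been argued that the free box has its own effective critical point, shifted from $\beta_c$ by roughly
$L^{-2}$~\cite{RGP}. Whether the torus behaviour reappears there has been the subject of much numerical work; see e.g.~\cite{BKW,WY,ZGFDG}.

For the weakly coupled hierarchical $|\varphi|^4$ model with $d\ge4$, this question was answered in~\cite{MPS,PS} by a renormalisation
group analysis. Near the effective critical point, the average field converges to a law proportional to $\exp(-x^4/4+sx^2/2)$, and the two-point
function levels off to a plateau. The same behaviour was conjectured for the Ising model on $\ZZ^d$, for all $d\ge4$,
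in~\cite[Section 1.3]{LPS}; see also~\cite{LPaS}. The available results on the Euclidean lattice concern periodic boundary conditions. A torus
plateau was established for the Ising model with $d>4$ in~\cite{LPS}. The plateau and the quartic law were established for the weakly
coupled $|\varphi|^4$ model with $d\ge4$ in~\cite{Park}, where free boundary conditions are listed as an open problem. Two obstacles are that the
box is not translation invariant, and that its effective critical point lies in the ordered phase of $\ZZ^d$. When $d=4$ there is a third,
since the bubble diagram diverges~\cite{DP}.

The present article treats the nearest-neighbour Ising model with $d=4$. We show that there is an effective critical point at which the
magnetisation converges to the law proportional to $\exp(-x^4/4)$, that the whole conjectured family of laws occurs, and that no other
law occurs on this scale of the susceptibility. We also identify the shape of the plateau. The conjecture in~\cite{LPS} further predicts that
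the shift and the width of the window are $L^{-2}(\log L)^{1/3}$ and $L^{-2}(\log L)^{-1/6}$, and that $s$ is asymptotically linear in $\beta$.
We do not prove these refinements. We determine the shift up to a power of $\log L$, and we express the order of the susceptibility in terms of the
bubble diagram.

Our method is to give the model a mass by deleting random current clusters. Deleting ordinary clusters makes the two-point function satisfy an
exact Riccati equation, similar to that of stochastic localisation~\cite{Eldan}. This lets us compare it with the Green function of a random walk
killed at the boundary. Deleting clusters of a current folded in a mirror multiplies the law of the magnetisation by a Gaussian factor. The
model remains ferromagnetic, so the Lee-Yang theorem and a classification due to Newman~\cite{Newman} then apply. Folded currents are taken
from~\cite{ADTW,DP}, and the weighted second-moment argument of Section~\ref{sec:lemmas} adapts one from~\cite{AD}. Our lower bound on the fourth
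cumulant is modelled on an argument of~\cite{LyPS} for loop-erased walk; a bound of a similar type is used in~\cite[Lemma 5.2]{3d}.

\subsection{Outline}
Section~\ref{sec:model} recalls the facts we need about the Ising model and random currents. Section~\ref{sec:results} states the main results,
along with two lemmas and three propositions, from which they are deduced in Section~\ref{sec:theorems}. Sections~\ref{sec:mode},
\ref{sec:tilt} and~\ref{sec:cumulants} prove Propositions~\ref{prop:mode}, \ref{prop:tilt} and~\ref{prop:cumulants}, respectively.
Section~\ref{sec:lemmas} proves Lemmas~\ref{lem:apriori} and~\ref{lem:hit}.

\subsection{Notation}
We write $|x|:=\max(1,\|x\|_\infty)$, and $Q_k(u)$ for the box of radius $k$ centred at $u$. Asymptotic symbols refer to $L\to\infty$, and are
uniform in $\beta$. We write $f\lesssim g$ for $f=O(g)$, and use subscripts to show dependence on a parameter. Throughout, $n:=\log L$.
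We write $f\preceq g$ if $f\le n^Cg$ for a constant $C$, and $n^{-\infty}$ for a quantity which is $O(n^{-A})$ for every $A$.

Inequalities between matrices are entrywise. For a matrix $K$, we let $\|K\|$ be the operator norm, $\|K\|_2$ the Hilbert-Schmidt norm, and
$\|K\|_{\row}$ the largest $\ell^2$ norm of a row. For vectors, $\|f\|$ and $(f,g)$ are the $\ell^2$ norm and inner product.

\section{The Ising model and random currents}
\label{sec:model}
Let $\av{\cdot}_\Gamma$ denote the zero-field Ising measure on a finite graph $\Gamma$, with weights $\exp(\beta\sum_{xy}\sigma_x\sigma_y)$.
We regard $G_\Gamma(x,y):=\av{\sigma_x\sigma_y}_\Gamma$ as a matrix, and set $\sigma_x=0$ for $x\notin\Gamma$. Deleting a set of vertices is
denoted $\Gamma\setminus A$, and deleting a set of edges $\Gamma-E$. We use the Griffiths, GHS, Lebowitz, Gaussian and Simon-Lieb inequalities freely.

Let $G(x)$ be the critical two-point function on $\ZZ^4$, and let $b_L:=\sum_{|x|\le L}G(x)^2$. For unit vectors $e$, for $L'\ge L\ge2$, and
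for small $t,h>0$, it is known that
\begin{gather}
\frac{1}{|x|^2\log(1+|x|)}\lesssim G(x)\lesssim|x|^{-2},\qquad |G(x+e)-G(x)|\lesssim|x|^{-3},\label{eq:G}\\
b_L\to\infty,\qquad b_{L'}-b_L\lesssim b_L\log(2L'/L)/\log L,\label{eq:bubble}\\
\av{\sigma_0\sigma_x}_{\beta_c-t}\lesssim|x|^{-2}e^{-c|x|\sqrt t/|\log t|^3},\qquad \av{\sigma_0}_{\beta_c,h}\lesssim h^{1/3}|\log h|.\label{eq:near}
\end{gather}
See~\cite{DP} for~\eqref{eq:G} and the divergence of $b_L$, \cite[Lemma 6.3]{AD} for the growth of $b_L$, and~\cite[Theorem 1.2]{Panis} and~\cite{AF}
for~\eqref{eq:near}. Combining~\eqref{eq:bubble} with the Messager-Miracle-Sol\'e inequality gives
\begin{equation}
G(x)\lesssim\sqrt{b_L/n}\;|x|^{-2},\qquad|x|\ge\sqrt L.\label{eq:envelope}
\end{equation}

We next recall the random current representation~\cite{Aizenman,AD}. Let $\PP^{A,B}_\Gamma$ be the law of independent currents $\nn_1,\nn_2$
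with sources $A,B$. The \emph{weight} of an event is its probability multiplied by $\av{\sigma_A}_\Gamma\av{\sigma_B}_\Gamma$. Under
$\PP_\Gamma^{xy,\emptyset}$, where $x=y$ is allowed, let $\bC$ be the cluster of $x$ in $\nn_1+\nn_2$. Let $Z_\Gamma$ be the sum over
sourceless currents, and set $\zeta_\Gamma(A):=Z_{\Gamma\setminus A}/Z_\Gamma$, which is decreasing in $\Gamma$. The weight of $\{\bC=C\}$ is
$\zeta_\Gamma(C)^2$ times a factor depending only on the graph induced on $C$.

Let $\Cl(A)$ be the union of the clusters meeting $A$ under $\PP_\Gamma^{\emptyset,\emptyset}$. The switching lemma, and conditioning on clusters, give
\begin{equation}
G_\Gamma(x,y)\PP^{xy,\emptyset}_\Gamma[v\in\bC]=G_\Gamma(x,v)G_\Gamma(v,y),\qquad
G_\Gamma(x,y)\PP^{xy,\emptyset}_\Gamma[\bC\cap A=\emptyset]=\EE\,G_{\Gamma\setminus\Cl(A)}(x,y).\label{eq:switch}
\end{equation}
List $A$ as $x_1,x_2,\ldots$, and let $G_k$ be the two-point function of $\Gamma\setminus\Cl(x_1,\ldots,x_{k-1})$. It follows that
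\begin{equation}
I_\Gamma^A(x,y):=G_\Gamma(x,y)\PP^{xy,\emptyset}_\Gamma[\bC\cap A\ne\emptyset]=\sum_k\EE\,G_k(x,x_k)G_k(x_k,y),\label{eq:sequential}
\end{equation}
and that $G_\Gamma-G_{\Gamma\setminus A}\le I_\Gamma^A$. Define $\pi_\Gamma(C):=|C|\,\PP^{\emptyset,\emptyset}_\Gamma[C\text{ is a cluster}]$.
Summing~\eqref{eq:switch} over singletons $A$ yields the matrix identity
\begin{equation}
\sum_C\pi_\Gamma(C)\,(G_\Gamma-G_{\Gamma\setminus C})=G_\Gamma^2.\label{eq:riccati}
\end{equation}
We also use the following bound~\cite[Proposition A.3]{AD}:
\begin{equation}
G_\Gamma(x,y)\PP^{xy,\emptyset}_\Gamma[v,w\in\bC]\le G_\Gamma(x,v)G_\Gamma(v,w)G_\Gamma(w,y)+G_\Gamma(x,w)G_\Gamma(w,v)G_\Gamma(v,y).\label{eq:kac}
\end{equation}

The \emph{backbone} from a source repeatedly follows the first unused odd edge, in a fixed order, until it meets another source~\cite{Aizenman,AF}.
Let $\bar\gamma$ be the set of edges inspected in producing a walk $\gamma$. For sources $\{x\}\cup A$, the event that the backbone from $x$ begins
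with $\gamma:x\to v$ has weight $\rho_\Gamma(\gamma)\av{\sigma_v\sigma_A}_{\Gamma-\bar\gamma}$. Here
$\rho_\Gamma(\gamma)/\tanh(\beta)^{|\gamma|}$ is decreasing in both $\Gamma$ and $\beta$. In particular
$G_\Gamma(x,y)=\sum_{\gamma:x\to y}\rho_\Gamma(\gamma)$, and
\begin{equation}
(G_\Gamma-G_{\Gamma\setminus A})(x,y)\le\sum_{\gamma:x\to y}\rho_\Gamma(\gamma)\ind(\gamma\cap A\ne\emptyset)\le\sum_{v\in A}G_\Gamma(x,v)G_\Gamma(v,y).\label{eq:backbone}
\end{equation}
If $\nn_1$ has two sources and backbone $\gamma$, and $\nn_2$ has sources $z,w$ (possibly equal), then
\begin{equation}
\PP[z\leftrightarrow\gamma\text{ in }\nn_1+\nn_2\mid\gamma]\ge\tfrac12\PP_\Gamma^{zw,\emptyset}[\bC\cap\gamma\ne\emptyset].\label{eq:half}
\end{equation}
Indeed, off $\bar\gamma$ the current $\nn_1$ is sourceless. If we discard it on $\bar\gamma$, a cluster $C$ avoiding $\gamma$ carries the factor
$\zeta_\Gamma(C)\zeta_{\Gamma-\bar\gamma}(C)$. By Cauchy-Schwarz and $G_{\Gamma-\bar\gamma}\le G_\Gamma$, the probability that $z\not\leftrightarrow\gamma$ is
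therefore at most $\PP_\Gamma^{zw,\emptyset}[\bC\cap\gamma=\emptyset]^{1/2}$.

Finally, let $\theta$ be a reflection of $\Gamma$ whose fixed vertices $\Sigma$ separate it into halves $\Gamma_\pm$. Let $\sC$ be the set of
vertices of $\Gamma_+$ connected to $\Sigma$ by the \emph{folded current} $\nn+\theta\nn$~\cite{ADTW,DP}. If $u\in\sC$, then switching along a
path from $u$ to $\Sigma$ changes the sources by $\{u,\theta u\}$, and preserves both the weight and the folded current. Given $\sC$, the
restrictions of $\nn$ and $\theta\nn$ to $\Gamma_+\setminus\sC$ are independent currents on that graph. For sourceless $\nn$ and $u,x,y\in\Gamma_+$, this gives
\begin{equation}
\PP[u\in\sC]=G_\Gamma(u,\theta u),\qquad G_\Gamma(x,y)-G_\Gamma(x,\theta y)=\EE\,G_{\Gamma_+\setminus\sC}(x,y).\label{eq:fold}
\end{equation}

\section{Effective critical points}
\label{sec:results}
\subsection{Definitions and main results}
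Let $\Lambda:=Q_L(0)\subset\ZZ^4$, with free boundary conditions. Let $M:=\sum_{x\in\Lambda}\sigma_x$ be the magnetisation, and
$\chi_L(\beta):=\av{M^2}_\Lambda/|\Lambda|$ the susceptibility. Define
\begin{equation}
\varphi(x):=\prod_{i=1}^4\cos\frac{\pi x_i}{2L},\qquad x\in\Lambda.
\end{equation}
For $s\in\RR$, let $Y_s$ be a random variable with density proportional to $\exp(-x^4/4+sx^2/2)$.

\begin{theorem}
\label{thm:main}
Let $\beta_L$ be any sequence such that $\chi_L(\beta_L)\asymp L^2\sqrt{b_L}$. Then, at $\beta=\beta_L$:
\begin{enumerate}
\item $L^{-2}\lesssim\beta_L-\beta_c\lesssim L^{-2}(\log L)^4$.
\item With $A_L:=16(\pi/4)^8\chi_L/L^4$, for every $\varepsilon>0$
$$L^{-8}\sum_{|x-y|\ge\varepsilon L}\big(G_\Lambda(x,y)/A_L-\varphi(x)\varphi(y)\big)^2\to0.$$
\item Every subsequence has a further subsequence along which, for some $s\in\RR$,
\begin{equation}
\frac{M}{\sqrt{\av{M^2}_\Lambda}}\Longrightarrow\frac{Y_s}{\sqrt{\EE(Y_s^2)}},\label{eq:limit}
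\end{equation}
with convergence of all moments.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{thm:window}
For every $s\in\RR$ there is a sequence $\beta_L(s)$, with $\chi_L(\beta_L(s))\asymp_sL^2\sqrt{b_L}$, for which~\eqref{eq:limit} holds as $L\to\infty$.
\end{theorem}

The effective critical point is $\beta_L(0)$. By~\eqref{eq:envelope}, the height $A_L$ of the plateau exceeds the infinite-lattice two-point function at
distance $L$ by a factor of order at least $\sqrt{\log L}$. By~\eqref{eq:G}, the susceptibility is $O(L^2\sqrt{\log L})$. Both are the orders
predicted in~\cite{LPS}.

\subsection{Intermediate results}
We abbreviate $b:=b_L$, $V:=L^4=\|\varphi\|^2$ and $\chi_*:=\sqrt{Vb}$, and we define
$$S:=\sum_x\varphi(x)\sigma_x,\qquad X:=S/\sqrt{V\chi_*}.$$
We view $\Lambda$ as a subgraph of the torus $\TT$ of side $8L$. Unless otherwise stated, $\beta$ lies in $J:=[\beta_c,\beta_c+n^5L^{-2}]$.
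We will use the scales
$$\omega:=\exp(n^{1/10}),\qquad\ell:=L\omega^{-10},\qquad\ell':=L\omega^{-15},\qquad R:=L^{1/100},\qquad r:=R^{1/200}.$$
A connected set $C$ is \emph{small} if $|C|\le\ell^2$ and its diameter is at most $\ell\omega$, and is \emph{big} otherwise. We let $K^{\far}$ be the matrix
obtained from $K$ by keeping only the entries with $|x-y|\ge\ell'$.

The first lemma provides estimates which are correct up to powers of $\log L$.
\begin{lemma}
\label{lem:apriori}
Let $\Gamma$ be a subgraph of $\TT$. Then:
\begin{enumerate}
\item $G_\Gamma(x,y)\preceq|x-y|^{-2}$.
\item Let $k\le L/2$ and $\Gamma':=\Gamma\cap Q_{2k}(u)$. For $x,y\in Q_k(u)$ and $A\subset Q_k(u)$,
$$0\le(G_\Gamma-G_{\Gamma'})(x,y)\preceq k^{-2},\qquad0\le1-\zeta_\Gamma(A)/\zeta_{\Gamma'}(A)\preceq|A|k^{-2}.$$
If $\Gamma$ contains $Q_{2k}(u)$, then also $|G_\Gamma(x,y)-G(x-y)|\preceq k^{-2}$.
\item Let $k\le L/n^5$. The sum of $\rho_\Gamma(\gamma)$ over walks from $u$, stopped on reaching $\partial Q_k(u)$, which have at most $k^2/n^{10}$ steps is
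at most $L^{-100}$. If $A\cap Q_k(u)=\emptyset$, then
\begin{equation}
\av{\sigma_u\sigma_A}_\Gamma\preceq k^{-2}\sum_{x\in Q_k(u)}\big(G_{\Gamma\cap Q_k(u)}(u,x)+L^{-50}\big)\av{\sigma_x\sigma_A}_\Gamma.\label{eq:simon}
\end{equation}
\end{enumerate}
\end{lemma}
In particular, the short-range part of any $G_\Gamma$ satisfies
\begin{equation}
\|G_\Gamma-G_\Gamma^{\far}\|\le n^{-\infty}L^2,\qquad\|G_\Gamma-G_\Gamma^{\far}\|_{\row}^2\le(1+o(1))b.\label{eq:short}
\end{equation}

The second lemma shows that a cluster meets a backbone less often, by a factor $1/b$, than a first-moment bound suggests.
\begin{lemma}
\label{lem:hit}
Let $\Gamma,\Gamma'$ be subgraphs of $\TT$, possibly at different $\beta\in J$. Under $\PP_\Gamma^{xy,\emptyset}$, let $\gamma$ be the backbone of $\nn_1$.
Let $e(v):=n^C$ if $v\in\Gamma'$ is within distance $5R$ of an edge of $\TT$ absent from $\Gamma$ or $\Gamma'$, and let $e(v):=r^{-1/2}$ otherwise.
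Then, for all $f,f':\TT\to[0,1]$,
\begin{align}
(f,I_{\Gamma'}^\gamma f')&\lesssim\EE\Big[\sum_{v\in\bC}\Big(b^{-1}G_{\Gamma'}f(v)\,G_{\Gamma'}f'(v)+L^4e(v)\Big)\Bigm|\gamma\Big],\label{eq:hit}\\
\sum_{C\text{ big}}\pi_{\Gamma'}(C)\ind(C\cap\gamma\ne\emptyset)&\lesssim
\EE\Big[\sum_{v\in\bC}\Big(b^{-1}\sum_uG^{\far}_{\Gamma'}(u,v)^2+\omega^{-9}+e(v)\Big)\Bigm|\gamma\Big].\label{eq:big}
\end{align}
\end{lemma}

Now let $\theta$ be the reflection $x_1\mapsto-x_1$, let $H:=\{x\in\Lambda:x_1>0\}$, and let $W:=\{x\in\Lambda:|x_1|\ge L/\log n\}$.
The following result says that $G_\Lambda$ is dominated by a single mode.
\begin{proposition}
\label{prop:mode}
Fix $\Theta>0$, and suppose $\beta\in J$ and $\|G_\Lambda\|\le\Theta\chi_*$. Then:
\begin{enumerate}
\item $\|G_\Lambda\|_{\row}^2\lesssim_\Theta b$, while $\|G_H\|=o(\chi_*)$ and $\|G_H^{\far}\|_{\row}^2=o(b)$.
\item $\|G_\Lambda^{\far}-\chi_*\av{X^2}_\Lambda\,\varphi\varphi^{\mathsf T}/V\|_2=o(\chi_*)$.
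\item $\sum_{x\in W}G_\Lambda(x,\theta x)\le\chi_*(\av{X^2}_\Lambda+o(1))$.
\end{enumerate}
\end{proposition}

The next result realises Gaussian tilts of a limit law by ferromagnets.
\begin{proposition}
\label{prop:tilt}
In the setting of Proposition~\ref{prop:mode}, suppose the law of $X$ converges to $\nu$ along a subsequence. Fix $t\ge0$, let $\nu_t$ be
the probability measure proportional to $e^{-tx^2}\nu(dx)$, and let $v_t$ be its variance. Along a further subsequence there are induced
subgraphs $\Gamma\subset\Lambda$, with $|\Lambda\setminus\Gamma|\le L^{5/2}$, such that the law of $X$ under $\av{\cdot}_\Gamma$ converges to $\nu_t$, and
$$\|G_\Gamma\varphi-\chi_*v_t\varphi\|=o(\chi_*\sqrt V),\qquad\|G_\Gamma\|_2^2\le(1+v_t^2+o(1))\chi_*^2.$$
\end{proposition}

Finally, we need bounds on the cumulants $\kappa_4$ and $\kappa_6$.
\begin{proposition}
\label{prop:cumulants}
Let $\Gamma\subset\Lambda$ be an induced subgraph with $|\Lambda\setminus\Gamma|\le L^{5/2}$, and let $\psi:=G_\Gamma\varphi$. Under $\av{\cdot}_\Gamma$:
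\begin{enumerate}
\item $0\le-\kappa_4(S)\lesssim b^{-1}\sum_v\psi(v)^4+o(V^2\chi_*^2)$.
\item $\kappa_6(S)\lesssim b^{-2}(\psi^3,G_\Gamma\psi^3)+o(V^3\chi_*^3)$.
\item If $\psi(v)\ge2\tau$ and $\sum_wG_\Gamma(v,w)^2\le B$ for all $v$ in a set $E$, then $-\kappa_4(S)\ge\tau^4|E|/(2B)$.
\end{enumerate}
\end{proposition}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:window}}
\label{sec:theorems}
We will use the following lemma, which is proved at the end of this section.
\begin{lemma}
\label{lem:shift}
For each $\Theta>0$ and all large $L$, there is $\beta^\Theta\in J$ at which $\|G_\Lambda\|=\Theta\chi_*$. Moreover, $\beta^\Theta-\beta_c\lesssim_\Theta n^4L^{-2}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:mode}(ii) and~\eqref{eq:short} imply $\chi_L(\beta^\Theta)\gtrsim\Theta\chi_*$, while $\chi_L(\beta_c)\lesssim L^2$. Hence
$\beta_c<\beta_L\le\beta^\Theta$ for some fixed $\Theta$. This gives the upper bound in Part~(i), and shows that Proposition~\ref{prop:mode} applies at $\beta_L$.
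Part~(ii) follows, as does the fact that $M$ and $S$ have the same limits after normalisation.
The largest row sum $\bar\chi$ of $G_\Lambda$ obeys $\partial_\beta\bar\chi\le8\bar\chi^2$ by the Lebowitz inequality. Since $1/\bar\chi$ is
$\gtrsim L^{-2}$ at $\beta_c$ and $o(L^{-2})$ at $\beta_L$, we obtain the lower bound in Part~(i).

By the Gaussian inequality, the laws of $X$ are uniformly sub-Gaussian in all subgraphs of $\Lambda$. Let $\nu$ be a subsequential limit on $\Lambda$, and
note that $v_0>0$. Apply Proposition~\ref{prop:cumulants} to the graphs given by Proposition~\ref{prop:tilt}. We have $\psi\lesssim_\Theta\chi_*$
pointwise, by Proposition~\ref{prop:mode}(i), and $\varphi^3\le\varphi$. Therefore, with absolute constants,
\begin{equation}
0\le-\kappa_4(\nu_t)\lesssim v_t^4,\qquad\kappa_6(\nu_t)\lesssim v_t^7,\qquad-\kappa_4(\nu_t)\gtrsim v_t^4\ \text{ if }v_t\le1.\label{eq:cumulants}
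\end{equation}
For the last bound we take $\tau=\chi_*v_t/10$ and $B=6b$. Since $\varphi\ge1/4$ on $Q_{L/2}(0)$, we may then take $|E|\ge V/3$.

By the Lee-Yang and Hurwitz theorems, the Fourier transform of every $\nu_t$ has only real zeros. Newman~\cite{Newman} proved that an even measure
with this property is either supported on $\{\pm x_0\}$, or has a density proportional to
\begin{equation}
x^{2j}\,e^{-\alpha x^4-\alpha'x^2}\prod_i(1+x^2/a_i^2)\,e^{-x^2/a_i^2},\label{eq:newman}
\end{equation}
where $j\ge0$ is an integer, $\alpha\ge0$, $\alpha'\in\RR$, $a_i>0$ and $\sum_ia_i^{-4}<\infty$.

We first exclude the two-point law. Let $G'_\Lambda$ be the two-point function at $\beta^\eta$, with $\eta$ small enough that $\beta^\eta\le\beta_L$.
The switching lemma and Griffiths' inequality give
$$\av{\sigma_x\sigma_y;\sigma_z\sigma_w}_\Lambda\ge G_\Lambda(x,z)\,\EE^{xz,\emptyset}_\Lambda G'_{\Lambda\setminus\bC}(y,w).$$
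We sum this against $\varphi$ in each variable, and bound $G'_\Lambda-G'_{\Lambda\setminus\bC}$ by~\eqref{eq:backbone} and~\eqref{eq:hit}. The result is
$\var(X^2)\ge v_0\eta-O_\Theta(\eta^2)-o(1)$, which is positive for small $\eta$.

So $\nu$ has the form~\eqref{eq:newman}, and $v_t\to0$ as $t\to\infty$. If $j\ge1$, then $\kappa_4(\nu_t)/v_t^2$ has a nonzero limit, which
contradicts~\eqref{eq:cumulants}. Thus $j=0$, and Laplace's method gives
$$\kappa_6(\nu_t)/v_t^6\to240\sum_ia_i^{-6}.$$
By~\eqref{eq:cumulants} the product in~\eqref{eq:newman} is therefore empty. It follows that $\kappa_4(\nu_t)/v_t^4\to-24\alpha$, and so $\alpha$ lies between
two positive absolute constants. Hence $\nu$ is the law of $(4\alpha)^{-1/4}Y_s$ for some $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:window}]
The function $g(s):=3-\EE(Y_s^4)/\EE(Y_s^2)^2$ is strictly increasing~\cite[Section 1.5.3]{MPS}. At $\beta^\Theta$, every limit law of $X$ has
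variance $\Theta$. Since $\alpha\asymp1$, its parameter is below $s-1$ if $\Theta$ is small enough, and above $s+1$ if $\Theta$ is large enough.
For large $L$, continuity then provides $\beta_L(s)$ between these two values at which $3-\av{M^4}_\Lambda/\av{M^2}_\Lambda^2=g(s)$.
By Theorem~\ref{thm:main}, every subsequential limit at $\beta_L(s)$ has parameter $s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:shift}]
We use a version of the Aizenman-Graham inequality~\cite{AG}, namely
\begin{equation}
G_\Lambda^2\le\|G_\Lambda\|_{\row}^2\,(G_\Lambda+2\beta\,\partial_\beta G_\Lambda).\label{eq:AG}
\end{equation}
To see this, work under $\PP_\Lambda^{xv,\emptyset}$. The event $\{z\in\bC\}$ has weight $G_\Lambda(x,z)G_\Lambda(z,v)$. Off this event, the Simon-Lieb inequality
bounds $G_\Lambda(v,z)$ by the sum of $\beta G_\Lambda(v,u)G_{\Lambda\setminus\bC}(u',z)$ over edges $uu'$ with $u\in\bC$. Conditioning instead on the
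cluster of $u'$ and $z$, and using~\eqref{eq:switch}, we find
$$G_\Lambda(x,v)\,\EE[\ind(u\in\bC)G_{\Lambda\setminus\bC}(u',z)]\le G_\Lambda(u,v)\av{\sigma_x\sigma_z;\sigma_u\sigma_{u'}}_\Lambda.$$
Summing over $v$ gives~\eqref{eq:AG}.

While $\beta\in J$ and $\|G_\Lambda\|\le\Theta\chi_*$, Proposition~\ref{prop:mode} gives $\|G_\Lambda\|_{\row}^2\lesssim_\Theta n$. Also
$\chi_L(\beta_c)\gtrsim L^2/n^3$, by~\eqref{eq:G} and~\eqref{eq:box} below. Summing the entries of~\eqref{eq:AG} and applying Cauchy-Schwarz then shows
$-\partial_\beta(1/\chi_L)\gtrsim_\Theta1/n$. This can hold only on an interval of length $O_\Theta(n^4L^{-2})$.
\end{proof}

\section{Proof of Proposition~\ref{prop:mode}}
\label{sec:mode}
Let small subsets $C$ of $\TT$ arrive as a Poisson process with rates $\pi_\TT(C)$, and let $D_p$ be the union of those which have arrived by time $p$.
For $\Omega\in\{\TT,\Lambda,H\}$ define
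$$K_p=K_p^\Omega:=\EE\,G_{\Omega\setminus D_p},\qquad\delta_p:=C\|K_p^{\far}\|_{\row}^2/b,\qquad\sE(x,y):=\omega^{-8}L^2|x-y|^{-2},$$
where $C$ is a large absolute constant. Note that $K_0=G_\Omega$ and $K^\Omega_p\le K^\TT_p$. We will follow $K_p$ as $p$ decreases from $p_0:=\omega/L^2$ to $0$.
We also set $p_1:=\sqrt\omega/L^2$.

The proof relies on three lemmas, which are proved at the end of this section.
\begin{lemma}
\label{lem:flow}
Let $p\le p_0$. Then:
\begin{enumerate}
\item $\var\,G_{\Omega\setminus D_p}(x,y)\preceq\omega^{-19}|x-y|^{-4}$.
\item If $\Gamma=\Omega\setminus D$, where $D$ is random and $\max_v\PP[v\in D]\preceq p_0$, then
$$\EE\sum_{C\text{ small}}|\pi_\TT(C)-\pi_\Gamma(C)|\,(G_\Gamma-G_{\Gamma\setminus C})=o(\sE).$$
\item $(1-\delta_p)K_p^2-\sE\le-\partial_pK_p\le K_p^2+\sE$.
\end{enumerate}
\end{lemma}

\begin{lemma}
\label{lem:bulk}
Let $\Omega=\TT$ and $\chi(p):=\sum_xK_p(0,x)$. For $p_1\le p\le p_0$,
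\begin{equation}
G(x)-n^Cp\le K_p(0,x)\le\min\big(G(x),\,C|x|^{-2}e^{-|x|\sqrt p/n^4}\big)+L^{-100}.\label{eq:start}
\end{equation}
There is a number $a$, with $n^{-C}\le a\lesssim\sqrt{b/n}$, for which the following holds. Let $p_2$ and $p_3$ be the smallest $p\ge0$ at which
$\chi(p)\le aL^2n^{-1/4}$ and $\chi(p)\le aL^2$, respectively. Then:
\begin{enumerate}
\item For $p_3\le p\le p_1$, we have $\|K_p^2\|_{\row}\lesssim a\chi(p)$, $\int_p^{p_1}\|K_q^2\|_{\row}\,dq\lesssim an^{1/10}$ and $\delta_p\lesssim n^{-4/5}$.
\item $K_{p_2}(x,y)\le n^{-\infty}L^{-2}$ whenever $|x-y|\ge L/(4\log n)$.
\item If $p_2>0$, then $n^{1/4}(1-\widehat K_{p_2}(k)/\chi(p_2))$ is $\gtrsim\min(n^{1/4},L^2\|k\|^2)$ for all $k$ in the dual of $\TT$, and equals
$(1+o(1))L^2\|k\|^2$ when $\|k\|\lesssim1/L$.
\end{enumerate}
\end{lemma}

For $\Omega\in\{\Lambda,H\}$, we identify vectors with step functions of $x/L$, and let $\Delta_\Omega$ be the Dirichlet Laplacian on the limiting
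domain. The lowest eigenvalue $E_\Omega$ of $-\Delta_\Omega$ is $\pi^2$ for $\Lambda$, with eigenfunction $\varphi$, and is $7\pi^2/4$ for $H$.
\begin{lemma}
\label{lem:box}
Let $\Omega\in\{\Lambda,H\}$ and suppose $p_3>0$. Let $\lambda_p:=\|K_p\|$ and $\mu(p):=n^{1/4}-aL^2(p_2-p)$.
\begin{enumerate}
\item Fix $\eta>0$. Uniformly over $p\ge0$ with $\eta-E_\Omega\le\mu(p)\le2$,
$$\|K_p/(aL^2)-(\mu(p)-\Delta_\Omega)^{-1}\|\to0.$$
\item Let $p_*$ be the smallest $p\ge0$ with $\lambda_p\le\eta_0\chi_*$, where $\eta_0$ is a small absolute constant. For $p_*\le q\le p\le p_3$ we have
$-\partial_q\lambda_q\ge\lambda_q^2/2$, and
\begin{equation}
\exp\int_q^p\lambda_{q'}\,dq'\lesssim\frac{\lambda_q}{\lambda_p},\qquad\|K_q^2\|_{\row}\lesssim\frac{\lambda_q^2}{L^2},\qquad
\|K_q-K_{p_1}\|_{\row}\lesssim an^{1/10}+\frac{\lambda_q}{L^2}.\label{eq:rows}
\end{equation}
If $\lambda_0\le\Theta\chi_*$ and $p_*\le\Theta/\chi_*$, then~\eqref{eq:rows} holds down to $q=0$, with constants depending on $\Theta$.
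\end{enumerate}
\end{lemma}

By~\eqref{eq:start} and~\eqref{eq:bubble} we have $\|K_{p_1}^{\far}\|_{\row}^2\lesssim bn^{-9/10}$. The last bound in~\eqref{eq:rows} therefore implies
\begin{equation}
\delta_q\lesssim n^{-4/5}+\lambda_q^2/\chi_*^2.\label{eq:delta}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:mode}]
Take $\Omega=\Lambda$, and set $p_*=0$ if $p_3=0$. We first argue under the additional assumption that $p_*\le\Theta'/\chi_*$ for some fixed
$\Theta'\ge\Theta$, and allow constants to depend on $\Theta'$.

Suppose $p_3>0$ and fix a small $\eta>0$. If $\mu(0)>\eta-\pi^2$, then $\lambda_0\lesssim_\eta L^2$. Otherwise define $p_4$ by $\mu(p_4)=\eta-\pi^2$.
Then $\lambda_{p_4}\sim aL^2/\eta$, and Lemma~\ref{lem:box}(ii) gives $p_4\le p_*+2/\lambda_{p_4}$. In either case $\mu(0)\ge-\pi^2-2\eta$. This
exceeds $1-E_H$, so $\|G_H\|\lesssim L^2$, and Part~(i) follows from~\eqref{eq:delta} and~\eqref{eq:short}. We also obtain $p_2\lesssim n^{1/4}/(aL^2)$.
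If $p_3=0$, these conclusions and the bound $\lambda_0\lesssim L^2$ follow directly from Lemmas~\ref{lem:flow} and~\ref{lem:bulk}.

We now consider Part~(ii). When $\lambda_q\asymp\chi_*$, the error $\delta_q$ is no longer small, and so we must also delete big clusters. Let
$\Gamma_q:=\Lambda\setminus(D_q\cup B_q)$, where each big set $C$ is added to $B_q$ at rate $\pi_{\Gamma_q}(C)$. Write $G_q:=G_{\Gamma_q}$, and let
$\sF_q$ be the natural filtration. By~\eqref{eq:riccati} and Lemma~\ref{lem:flow}(ii),
\begin{equation}
G_q+\int_0^q(G_{q'}^2+\Xi_{q'})\,dq'\quad\text{is a martingale},\label{eq:martingale}
\end{equation}
where $\EE|\Xi_q|\le\sE$ and $|\Xi_q|\preceq1$ entrywise. In particular $\EE\|\Xi_q\|_2\le n^{-\infty}L^4$.
Conditioning on the whole Poisson process, and using~\eqref{eq:backbone}, \eqref{eq:big} and Lemma~\ref{lem:flow}(i), we find for $p\le p'\le p_0$ that
\begin{equation}
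\EE\big[G_{\Lambda\setminus D_{p'}}-G_{\Lambda\setminus(D_{p'}\cup B_p)}\big]\lesssim K_{p'}\,\mathrm{diag}(\alpha_p)\,K_{p'}+p_0\sE,\qquad
\alpha_p(v):=\frac1b\int_0^p\EE\sum_uG_q^{\far}(u,v)^2\,dq.\label{eq:effect}
\end{equation}

Let $P$ be the orthogonal projection onto $\varphi^\perp$. We claim that
\begin{equation}
\EE\|PG_q\|=o(\chi_*),\qquad0\le q\le p_0.\label{eq:perp}
\end{equation}
We may suppose that $p_4$ is defined and $q\le p_4$, since otherwise $\lambda_q\lesssim_\eta L^2$. Write $K=K_{p_4}$, $\lambda=\lambda_{p_4}$ and
$U:=G_{\Lambda\setminus D_{p_4}}-G_{p_4}\ge0$. By~\eqref{eq:delta}, $\alpha_{p_4}\lesssim p_4n^{-4/5}+1/\chi_*=o(1/\lambda)$, so the entries of $\EE U$ sum to
$o(\lambda V)$. By~\eqref{eq:rows}, the entries of $K^5$ are $O(\lambda^5/V)$. Therefore, using Lemma~\ref{lem:flow}(i),
$$\EE\|U\|^6\le\EE\,\mathrm{Tr}(U^6)\le\EE\,\mathrm{Tr}(UK^5)+n^{-\infty}L^{12}=o(\lambda^6).$$
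Together with Lemma~\ref{lem:box}(i), this gives $\EE\|PG_{p_4}\|\lesssim\eta\lambda$.

Next define matrices $N_p$ by $N_q=\mathrm{Id}$ and $\partial_pN_p=G_pN_p$. By~\eqref{eq:martingale}, $G_pN_p+\int_q^p\Xi N$ is a martingale.
We stop it at $p_4$, or earlier if $\int_q^p(\|G_{q'}\|-\lambda_{q'})_+\,dq'$ reaches $1$. The latter has probability $n^{-\infty}$, by
Lemma~\ref{lem:flow}(i). Up to the stopping time, \eqref{eq:rows} gives $\|N_p\|\lesssim\chi_*/\lambda$. Optional stopping now yields
$\EE\|PG_q\|\lesssim\eta\chi_*$. Since $\eta$ is arbitrary, \eqref{eq:perp} follows.

To pass to the Hilbert-Schmidt norm, take $q\le p:=A/\chi_*$ with $A$ large, so that $\lambda_p\lesssim\chi_*/A$. By~\eqref{eq:martingale},
$G_q=\EE[G_p+\int_q^p(G^2+\Xi)\mid\sF_q]$. Hence~\eqref{eq:short}, \eqref{eq:delta} and~\eqref{eq:perp} imply
$$\EE\|PG_q^{\far}\|_2\le\|K_p^{\far}\|_2+\|G_\Lambda\|_2\int_q^p\EE\|PG_{q'}\|\,dq'+o(\chi_*)\lesssim\chi_*/A.$$
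Since $A$ is arbitrary and $G_q$ is symmetric, we conclude that uniformly for $q\lesssim1/\chi_*$
\begin{equation}
\EE\|G_q^{\far}-g_q\varphi\varphi^{\mathsf T}/V\|_2=o(\chi_*),\qquad g_q:=(\varphi,G_q\varphi)/V.\label{eq:rankone}
\end{equation}
The case $q=0$ is Part~(ii). We note also that~\eqref{eq:martingale} gives
\begin{equation}
\int_0^p\EE(g_q^2)\,dq\le g_0+o(\chi_*).\label{eq:energy}
\end{equation}

For Part~(iii), we evaluate $G_0=\EE[G_p+\int_0^p(G^2+\Xi)]$ at $(x,\theta x)$ and sum over $x\in W$. By~\eqref{eq:rankone}
and~\eqref{eq:energy}, the integral contributes at most $g_0+o(\chi_*)$. For the other term, \eqref{eq:start} shows that
$K_q^2(x,\theta x)\le\|K_q-K_{p_1}\|_{\row}^2+n^{-\infty}$. Integrating Lemma~\ref{lem:flow}(iii) down from $p_2$, and using Lemma~\ref{lem:bulk} and~\eqref{eq:rows}, gives
$$K_p(x,\theta x)\lesssim n^{-\infty}L^{-2}+p_2a^2n^{1/5}+\lambda_p/V\lesssim(n^{-1/20}+1/A)\,\chi_*/V.$$
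Part~(iii) follows on letting $A\to\infty$.

It remains to remove the assumption on $p_*$. We may take $\Theta\ge1$. Suppose that $0<p_*\le\Theta'/\chi_*$, and choose $p'\ge p_*$ with
$\lambda:=\lambda_{p'}=c\chi_*/\Theta$, where $c$ is a small absolute constant. Let $f\ge0$ be the corresponding unit eigenvector of $K_{p'}$. By~\eqref{eq:rows},
$K_{p'}f\lesssim\lambda/L^2$ pointwise, with an absolute constant. By~\eqref{eq:rankone} and~\eqref{eq:energy},
$\sum_v\alpha_{p_*}(v)\le(\Theta+o(1))\chi_*/b$. Therefore~\eqref{eq:effect} gives $\EE(f,G_qf)\ge\lambda/2$ for all $q\le p_*$.
Now~\eqref{eq:martingale} implies $(\Theta+o(1))\chi_*\ge p_*\lambda^2/4$, and so $p_*\le C\Theta^3/\chi_*$ with $C$ independent of $\Theta'$.
Finally, $\|G_\Lambda\|$ is increasing in $\beta$, while $p_*$ is continuous in $\beta$ and vanishes at $\beta_c$. Taking $\Theta'=2C\Theta^3$, we see that the
assumption holds for all large $L$.
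\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
For every $\Gamma\subset\TT$, Lemma~\ref{lem:apriori}(i) and~\eqref{eq:switch} give
\begin{equation}
\sum_{C\ni v}\pi_\Gamma(C)\preceq1,\qquad\sum_{C\ni v,w,\ C\text{ small}}\pi_\Gamma(C)\preceq\ell^2|v-w|^{-4}.\label{eq:rates}
\end{equation}
If $C$ is small, then~\eqref{eq:backbone} and Cauchy-Schwarz give
$$(G_\Gamma-G_{\Gamma\setminus C})(x,y)^2\preceq|x-y|^{-4}\,\ell^2\sum_{v\in C}\big(|x-v|^{-4}+|y-v|^{-4}\big).$$
Since $p_0\ell^2=\omega^{-19}$, Part~(i) follows from the Poincar\'e inequality for Poisson processes.

Now let $C\ni v$ be small, and suppose the distance $d_v$ from $v$ to $\TT\setminus\Omega$ is at least $4\ell\omega$. We compare $\zeta_\TT(C)$ with $\zeta_\Omega(C)$ by
Lemma~\ref{lem:apriori}(ii). We compare $\zeta_\Omega(C)$ with $\zeta_\Gamma(C)$ by differentiating $\log Z$ in the couplings at $C$ and at $D$, and
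applying the Lebowitz inequality. This gives
$$|\pi_\TT(C)-\pi_\Gamma(C)|\preceq(\pi_\TT(C)+\pi_\Gamma(C))\Big(\frac{\ell^2}{d_v^2}+\sum_{w\in C}\sum_{w'\in D}|w-w'|^{-4}\Big),$$
which is trivially true if $C$ touches $D$. By~\eqref{eq:rates}, for every $v$ the sum of the left-hand side over small $C\ni v$ has mean
$\preceq\omega^{-19}+\min(1,\ell^2\omega^2/d_v^2)$. Inserting this into~\eqref{eq:backbone} proves Part~(ii).

Finally, $-\partial_pK_p=\EE\sum_{C\text{ small}}\pi_\TT(C)(G_\Gamma-G_{\Gamma\setminus C})$ with $\Gamma=\Omega\setminus D_p$. By Part~(ii) we may replace
$\pi_\TT$ by $\pi_\Gamma$. By~\eqref{eq:riccati}, the sum is then $G_\Gamma^2$ minus the contribution of big sets. That contribution is nonnegative, and is
bounded by~\eqref{eq:backbone} and~\eqref{eq:big}. Part~(i) lets us replace each $G_\Gamma$ by $K_p$, which proves Part~(iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bulk}]
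Singletons arrive at a rate bounded below. So $\TT\setminus D_p$ lies inside a graph from which each edge is deleted independently with probability $cp$.
Correlations are concave in the hyperbolic tangent of each coupling. As in~\cite{ACCN}, Jensen's inequality then bounds $K_p$ by $G_\TT$ at $\beta-c'p$.
This in turn is at most the periodisation of the two-point function of $\ZZ^4$~\cite[Section 1.4]{LPS}. The upper bound in~\eqref{eq:start} now follows
from~\eqref{eq:near}, and the lower bound from Lemmas~\ref{lem:apriori} and~\ref{lem:flow}(iii).

Let $d(k):=1-\widehat K_p(k)/\chi(p)$, which lies in $[0,1]$ because $K_p$ is positive semidefinite. Define
$$a:=8\chi(p_0)^2\Big/\sum_x\|x\|^2K_{p_0}(0,x).$$
By~\eqref{eq:start} and~\eqref{eq:G}, $p\chi(p)$ lies between two powers of $n$ on $[p_1,p_0]$, and $a\ge n^{-C}$. By~\eqref{eq:envelope}, half of the mass
of $K_{p_0}$ lies at distances whose square is $\gtrsim\chi(p_0)/\sqrt{b/n}$, so $a\lesssim\sqrt{b/n}$. At $p_0$, \eqref{eq:start} also gives
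$d(k)\sim\|k\|^2\chi/a$ for $\|k\|\le k_0:=n^{-C'}\sqrt{p_0}$, with $C'$ large, and $d(k)\ge n^{-C}$ for $\|k\|\ge k_0$.

We let $p$ decrease to $p_3$ under the assumption $\delta_p\le\delta:=n^{-3/4}$. The bounds we obtain improve on this assumption, so it holds throughout
by continuity. Let $u:=\log(\chi(p)/\chi(p_0))$, so that $u\lesssim n^{1/10}$. Summing Lemma~\ref{lem:flow}(iii) against $1$ and against $1-\cos(k\cdot x)$ gives,
for $k\ne0$,
$$-\partial_p\chi=(1+O(\delta))\chi^2,\qquad\partial_ud=d(1-d)+O(\delta d).$$
Here $\sE$ is absorbed because $\chi^2d\ge\omega^{-4}L^4$. Thus $y:=1/d-1$ satisfies $\partial_uy=-y+O(\delta(1+y))$, and so
\begin{equation}
y(k)=\frac{(1+o(1))\,a}{\|k\|^2\chi}+O(\delta)\quad(\|k\|\le k_0),\qquad y(k)\lesssim n^Ce^{-u}+\delta\quad(\|k\|\ge k_0).\label{eq:fourier}
\end{equation}
This proves Part~(iii).

Once $u\ge C\log n$, \eqref{eq:fourier} shows that $\widehat K_p(k)\le\chi/10$ unless $\|k\|^2\lesssim a/\chi$. Parseval's identity then gives
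$\|K_p^3\|_{\row}\le\chi\|K_p^2\|_{\row}/10+Ca\chi^2$, and hence
$$\partial_u\|K_p^2\|_{\row}\le\tfrac3{10}\|K_p^2\|_{\row}+Ca\chi.$$
Since $\chi$ grows like $e^u$, and $u\gtrsim n^{1/10}$ at $p_1$, we obtain $\|K_p^2\|_{\row}\lesssim a\chi$ for $p\le p_1$. Integrating gives the second bound in Part~(i).
By~\eqref{eq:start} and~\eqref{eq:bubble}, $\delta_p\lesssim n^{-9/10}$ for $p\ge p_1$. For $p\le p_1$ it therefore satisfies $\delta_p\lesssim n^{-9/10}+a^2n^{1/5}/b\lesssim n^{-4/5}$.

For Part~(ii), let $\kappa:=(\log n)^3/L$ and $f:=\chi^{-1}\sum_xK_p(0,x)(\cosh\kappa x_1-1)$. As above,
$\partial_uf\le f(1+f)(1+O(\delta))+\omega^{-4}$, and $f\sim\kappa^2\chi/a$ at $p_0$. Hence $f\le1$ down to $p_2$. The mass of $K_{p_2}$ beyond distance
$L/(8\log n)$ is therefore $n^{-\infty}L^2$. Applying~\eqref{eq:mean} below, with $k=L/n^5$, turns this into the stated pointwise bound.
\end{proof}

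\begin{proof}[Proof of Lemma~\ref{lem:box}]
Let $\Omega'$ be the set of vertices at distance at least $L/\log n$ from $\TT\setminus\Omega$, and let $x,y\in\Omega'$. A backbone from $x$ which leaves $\Omega$
must travel a further distance $L/n^5$ after first reaching distance $L/(2\log n)$. By Lemma~\ref{lem:apriori}(iii), apart from weight $L^{-50}$, it visits at least
$L^2/n^{21}$ vertices in doing so. Markov's inequality and Lemma~\ref{lem:bulk}(ii) then give $(K^\TT_{p_2}-K^\Omega_{p_2})(x,y)\le n^{-\infty}L^{-2}$.
Up to this error, $K^\Omega_{p_2}/\chi(p_2)$ thus lies between the restrictions to $\Omega'$ and to $\Omega$ of the stochastic matrix $K^\TT_{p_2}/\chi(p_2)$.

Let $\Pi$ be either restriction. The solution of $-\partial_pU=U^2$ with $U_{p_2}=\chi(p_2)\Pi$ is a Green function of the killed random walk:
$$U_p=aL^2\,\Pi\,[n^{1/4}(1-\Pi)+\mu(p)\Pi]^{-1}.$$
By Lemma~\ref{lem:bulk}(iii), the quadratic forms $n^{1/4}(1-\Pi)$ $\Gamma$-converge to the Dirichlet form on $H_0^1$, and bounded sequences of
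bounded energy are precompact in $L^2$. Hence $U_p/(aL^2)$ converges in norm to $(\mu(p)-\Delta_\Omega)^{-1}$, for both choices of $\Pi$.
Multiplying the equation by $1-O(n^{-4/5})$ changes $\mu$ by $o(1)$. The additive errors have norm $n^{-\infty}L^2$, and are amplified by at most a power of $n$.
Since squaring is monotone on nonnegative matrices, Lemma~\ref{lem:flow}(iii) traps $K_p$ between two matrices with the same norm limit. This proves
Part~(i) for as long as $\delta_p\lesssim n^{-4/5}$. In particular it holds at $p_3$, where $\mu=1+o(1)$, so $\lambda_{p_3}\asymp aL^2$.

For Part~(ii), assume~\eqref{eq:delta} holds down to $q$ with a large constant, and choose $\eta_0$ small in terms of this constant. Testing
Lemma~\ref{lem:flow}(iii) on the top eigenvector gives $-\partial_q\lambda_q\ge(1-\delta_q-n^{-\infty})\lambda_q^2$. This implies $-\partial_q\lambda_q\ge\lambda_q^2/2$, and the
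first bound in~\eqref{eq:rows} with an absolute constant. Next, up to negligible errors, we have $K_q\le K_{p_3}+\int_q^{p_3}K^2$. We also have
$K_q\le K_{p_3}N_q$, where $N_{p_3}=\mathrm{Id}$ and $-\partial_qN_q=N_qK_q$, so that $\|N_q\|\lesssim\lambda_q/\lambda_{p_3}$. Therefore
$K_q^2\le K_{p_3}^2N_q+(\int_q^{p_3}K^2)K_q$. Writing $F(q):=\int_q^{p_3}\|K^2\|_{\row}$ and using Lemma~\ref{lem:bulk}(i), we obtain
$$-F'(q)=\|K_q^2\|_{\row}\le\lambda_q\,(Ca+F(q)).$$
Gr\"onwall's inequality gives $a+F(q)\lesssim\lambda_q/L^2$. This proves the rest of~\eqref{eq:rows}, and so improves the assumed constant in~\eqref{eq:delta}.
The extension to $q<p_*$ is identical, since then $\int_0^{p_*}\lambda\le\Theta^2$. Finally, in the range of Part~(i) the upper comparison gives
$\lambda_p\lesssim_\eta aL^2$, so that $\delta_p\lesssim n^{-4/5}$ there, as required.
\end{proof}

\section{Proof of Proposition~\ref{prop:tilt}}
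\label{sec:tilt}
In this section $\Gamma$ is a $\theta$-symmetric induced subgraph of $\Lambda$, and constants may depend on $\Theta$ and $t$. Define
$$O:=\chi_*^{-1}\sum_{x\in W}\sigma_x\sigma_{\theta x}.$$
Let $m_x$ be the conditional mean of $\sigma_x$ given the spins on the mirror $\Sigma=\{x_1=0\}$. Given these spins, the two halves are independent and
identically distributed, so the conditional mean of $O$ is $\widehat O:=\chi_*^{-1}\sum_{x\in W}m_x^2$. Let
$\widehat X:=(V\chi_*)^{-1/2}\sum_{x\in W}\varphi(x)m_x$. Then
\begin{equation}
Y:=\widehat O-\widehat X^2\ge\chi_*^{-1}\sum_{x\in W}\Big(m_x-\sqrt{\chi_*/V}\,\varphi(x)\widehat X\Big)^2\ge0.\label{eq:Y}
\end{equation}
For $x,y\in H$, the mean conditional covariance of $\sigma_x$ and $\sigma_y$ is $T(x,y):=G_\Gamma(x,y)-G_\Gamma(x,\theta y)$, and $0\le T\le G_H$ by~\eqref{eq:fold}.
Proposition~\ref{prop:mode} and the Lebowitz inequality therefore give, uniformly in $\Gamma$,
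\begin{equation}
\av{(X-\widehat X)^2}_\Gamma=o(1),\qquad\av{O^2}_\Gamma\le\av{O}_\Lambda^2+2\|G_\Lambda\|_2^2/\chi_*^2\lesssim1.\label{eq:moments}
\end{equation}
All moments of $X$ and $\widehat X$ are bounded, by the Gaussian inequality.

We define a Markov process $\Gamma_t$, with $\Gamma_0=\Lambda$, as follows. Each remaining vertex $u\in W\cap H$ rings at rate $2/\chi_*$. When it rings, we sample
a sourceless current on $\Gamma_t$ and fold it. If $u\notin\sC$, we delete the folded cluster $C$ of $u$, together with $\theta C$. Let $\mathcal L$ be the
generator. The following lemma is proved at the end of this section.
\begin{lemma}
\label{lem:generator}
For every $j\ge1$:
\begin{enumerate}
\item $\mathcal L\av{X^{2j}}_\Gamma=-\av{O;X^{2j}}_\Gamma$.
\item $\mathcal L\av{O}_\Gamma\le-\av{\widehat O;\widehat O}_\Gamma+o(1)$.
\item The martingale part of $\av{X^{2j}}_{\Gamma_t}$ tends to $0$ in $L^2$.
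\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:tilt}]
By~\eqref{eq:moments}, we have $\av{O-X^2}_\Gamma=\av Y_\Gamma+o(1)$ and $\av{O;X^2}_\Gamma=\av{\widehat O;\widehat X^2}_\Gamma+o(1)$. Since $\widehat O$ and $Y$ are nonnegative,
Lemma~\ref{lem:generator} gives
$$\mathcal L\av{O-X^2}_\Gamma\le-\av{\widehat O;Y}_\Gamma+o(1)\le C\av{O-X^2}_\Gamma+o(1).$$
Initially $\av{O-X^2}_\Lambda\le o(1)$, by Proposition~\ref{prop:mode}(iii). Gr\"onwall's inequality then shows that $\EE\av Y_{\Gamma_{t'}}\to0$
uniformly for $t'\le t$. Since $Y$ is bounded in $L^2$, H\"older's inequality lets us replace $O$ by $X^2$ in Lemma~\ref{lem:generator}(i). Therefore
\begin{equation}
\av{X^{2j}}_{\Gamma_{t'}}=\av{X^{2j}}_\Lambda-\int_0^{t'}\av{X^2;X^{2j}}_{\Gamma_u}\,du+o(1)\label{eq:ode}
\end{equation}
in probability, uniformly for $t'\le t$. Also $\EE|\Lambda\setminus\Gamma_t|\preceq L^2$, by~\eqref{eq:rates}.

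We can thus choose a realisation for each $L$ such that~\eqref{eq:ode} holds for all $j$, $\av Y_{\Gamma_t}\to0$ and $|\Lambda\setminus\Gamma_t|\le L^{5/2}$.
The moments are monotone in time, so along a subsequence the laws of $X$ converge at all times to laws $\nu'_u$, which satisfy~\eqref{eq:ode} exactly.
Multiplying $\nu'_u$ by $\exp(-\int_0^u\var(\nu'_{u'})\,du')$ gives measures obeying $\tilde\nu_{t'}=\nu-\int_0^{t'}x^2\tilde\nu_u\,du$. The only solution
is $e^{-t'x^2}\nu$, and so $\nu'_t=\nu_t$.

Let $\Gamma=\Gamma_t$. Since $G_\Gamma\varphi(x)=\sqrt{V\chi_*}\av{\sigma_xX}_\Gamma$, the estimate for $G_\Gamma\varphi$ on $W$ follows from~\eqref{eq:Y}
and~\eqref{eq:moments}. The $o(V)$ remaining vertices are covered by $G_\Gamma\varphi\lesssim\chi_*$. Finally, the matrix $G_\Gamma(x,\theta y)$ on $W\cap H$ is
positive semidefinite, with trace $\chi_*(v_t+o(1))/2$. Since $T\le G_H$, the restriction of $G_\Gamma^{\far}$ to $W\times W$ has Hilbert-Schmidt norm at most
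$(v_t+o(1))\chi_*$. The other entries are handled by Proposition~\ref{prop:mode}(ii) and~\eqref{eq:short}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:generator}]
Represent a $\theta$-symmetric field $h\ge0$ by a ghost vertex placed on $\Sigma$. By~\eqref{eq:fold}, the folded cluster of $u$ avoids $\Sigma$ and the
ghost with probability $1-\av{\sigma_u\sigma_{\theta u}}_h$. Summing over the values of this cluster gives
\begin{equation}
\av{(1-\sigma_u\sigma_{\theta u})F}_\Gamma=\sum_C\PP_u(C)\,\av F_{\Gamma\setminus(C\cup\theta C)}\label{eq:mirror}
\end{equation}
for $F=e^{(h,\sigma)}$. Here $\PP_u(C)$ is the zero-field probability that $u\notin\sC$ and that its folded cluster is $C$. Differentiating in $h$
extends~\eqref{eq:mirror} to all polynomials $F$ in the variables $\sigma_x+\sigma_{\theta x}$. Thus $\mathcal L\av F_\Gamma=-\av{O;F}_\Gamma$, which contains Part~(i).

Now take $F=\chi_*^{-1}\sum_{x\in W\cap H}(\sigma_x+\sigma_{\theta x})^2=O+2|W\cap H\cap\Gamma|/\chi_*$. This gives
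$$\mathcal L\av O_\Gamma=-\av{O;O}_\Gamma+\frac4{\chi_*^2}\sum_{u,x\in W\cap H}\EE\,G_{\Gamma_+\setminus\sC}(u,x)^2.$$
By~\eqref{eq:fold}, each summand is at most $G_\Gamma(u,x)T(u,x)=T(u,x)^2+G_\Gamma(u,\theta x)T(u,x)$. By the conditional independence of the halves and
Jensen's inequality, the mean conditional variance of $O$ is at least $4\chi_*^{-2}\sum T(u,x)^2$. Moreover,
$\sum G_\Gamma(u,\theta x)T(u,x)=o(\chi_*^2)$, by $T\le G_H$, Lemma~\ref{lem:apriori}(i) and Proposition~\ref{prop:mode}(i). This proves Part~(ii).

For Part~(iii), explore successively the $j$ backbones of a current with $2j$ sources. Families which avoid $C\cup\theta C$ do not lose weight when this set is deleted.
The jump of $\av{X^{2j}}_\Gamma$ is thus at most the normalised weight of families in which some backbone meets it. Given the earlier backbones, each one is a
backbone in a subgraph of $\Gamma$, and the later ones are bounded by the Gaussian inequality. For small $C$, \eqref{eq:backbone} then bounds the jump by
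$n^C|C|L^{-2}$. By~\eqref{eq:rates}, such jumps contribute $\preceq\ell^2/L^2$ to the mean quadratic variation.

Jumps due to big $C$ are bounded, so it suffices to bound their mean sum. Given $\sC$, the folded clusters are ordinary clusters of
$\Gamma':=\Gamma_+\setminus\sC$, and~\eqref{eq:big} applies to $\Gamma'$ and to $\theta\Gamma'$. By Proposition~\ref{prop:mode}(i), the mean sum is at most a constant
times $o(1)+V^{-1}\EE\sum_ve(v)$. This tends to $0$, since the deleted set, $\sC$ and the earlier backbones have mean size $\preceq L^3$.
\end{proof}

\section{Proof of Proposition~\ref{prop:cumulants}}
\label{sec:cumulants}
We will use the following lemma, which is proved at the end of this section.
\begin{lemma}
\label{lem:arm}
Let $\Gamma'$ be a finite graph, and let $\psi':=G_{\Gamma'}f$ with $f\ge0$. Suppose $\psi'(v)\ge\tau$ and $\sum_wG_{\Gamma'}(v,w)^2\le B$ for all $v\in E'$.
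Then $\|G_{\Gamma'}(u,\cdot)\ind_{E'}\|\le2\sqrt B\,\psi'(u)/\tau$ for every $u$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:cumulants}]
Let $U_4$ be the Ursell function, and let $\xi(x):=-\sum_{y,z,w}U_4(x,y,z,w)\varphi(y)\varphi(z)\varphi(w)$. Expand the four-point function in the backbone from $x$.
Since $G_{\Gamma-\bar\gamma}\ge G_{\Gamma\setminus\gamma}\ge G_\Gamma-I_\Gamma^\gamma$, it follows from~\eqref{eq:hit} and~\eqref{eq:switch} that
\begin{equation}
\xi(x)\le3\sum_y\varphi(y)\sum_{\gamma:x\to y}\rho_\Gamma(\gamma)\,(\varphi,I_\Gamma^\gamma\varphi)\lesssim G_\Gamma(\psi F)(x),\qquad F:=\psi^2/b+L^4e.\label{eq:tree}
\end{equation}
This holds for every subgraph of $\Lambda$. In our setting the average of $e$ over $\Lambda$ is $O(L^{-c})$, which gives Part~(i).

For Part~(ii), write $v:=\av{S^2}_\Gamma$ and $k:=-\kappa_4(S)$, and let $v-d_\gamma$ and $k_\gamma$ be the same quantities on $\Gamma-\bar\gamma$. Let $\sum^*$ denote
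the sum over $x$, $y$ and $\gamma:x\to y$, with weight $\varphi(x)\varphi(y)\rho_\Gamma(\gamma)$, so that $\sum^*1=v$. The backbone expansion gives
$$\av{S^6}_\Gamma\le5\sum\nolimits^*\big[3(v-d_\gamma)^2-k_\gamma\big],\qquad\av{S^4}_\Gamma\ge3\sum\nolimits^*\big[v-d_\gamma-n^CL^2|\gamma|\big],$$
where the last term accounts for sources lying on $\gamma$. We have $\sum^*|\gamma|^j\preceq L^{6+2j}$ for $0\le j\le2$.
Since $\kappa_6(S)=\av{S^6}_\Gamma-15v^3+15vk$, we obtain
\begin{equation}
\kappa_6(S)\le15\sum\nolimits^*d_\gamma^2+5\sum\nolimits^*(k-k_\gamma)+o(V^3\chi_*^3).\label{eq:k6}
\end{equation}
By~\eqref{eq:hit}, Jensen's inequality and~\eqref{eq:kac}, the first sum is $\lesssim(\psi F,G_\Gamma(\psi F))$.

For the second sum, recall that $-U_4$ is twice the weight of the event that its four sources lie in one cluster. A cluster avoiding $\gamma$ does not lose weight
when $\bar\gamma$ is deleted. Hence $k_\gamma$ is at least the mean value of $k$ on $\Gamma\setminus\Cl(\gamma)$. For a single vertex $u$, the switching lemma with a ghost
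vertex gives
$$\EE\big[\av{e^{hS}}_{\Gamma\setminus\Cl(u)}^2\big]=\av{e^{hS}}_\Gamma^2-\av{\sigma_ue^{hS}}_\Gamma^2.$$
Let $v',k'$ be the values of $v,k$ on $\Gamma\setminus\Cl(u)$. Comparing the coefficients of $h^2$ and $h^4$ yields
$$k-\EE k'=4\psi(u)\xi(u)-6\,\EE(v-v')^2\le4\psi(u)\xi(u).$$
We apply this to the vertices of $\gamma$ in turn, bound each $\xi$ by~\eqref{eq:tree}, and use~\eqref{eq:sequential}. The result is
$$k-k_\gamma\lesssim(\varphi,I_\Gamma^\gamma(\psi F))+n^CL^8R^2|\gamma|^{3/2}.$$
The last term accounts for the increase of $e$ near $\Cl(\gamma)$, using $\EE|\Cl(\gamma)|\preceq|\gamma|+1$ and $\sum_{w\in A}|w|^{-2}\lesssim|A|^{1/2}$.
It is negligible in~\eqref{eq:k6}. A further application of~\eqref{eq:hit} bounds the second sum by $C(\psi F,G_\Gamma(\psi F))+o(V^3\chi_*^3)$. This proves Part~(ii).

For Part~(iii), recall from~\cite{Aizenman} that $-U_4(x,y,z,w)=2G_\Gamma(x,y)G_\Gamma(z,w)\PP_\Gamma^{xy,zw}[x\leftrightarrow z]$. By~\eqref{eq:half}, this gives
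$k\ge\sum^*(\varphi,I_\Gamma^\gamma\varphi)$. Let $\eta$ be an initial segment of a backbone from $x$, with endpoint $u$, and let $\eta^-$ be the set of vertices it visits
before its final one. Let $G_\eta$ be the two-point function of $\Gamma\setminus\Cl(\eta^-)$. Define $\psi_\eta:=G_\eta\varphi$ and
$\bar\psi_\eta:=G_{\Gamma-\bar\eta}(\varphi\ind_{\Gamma\setminus\eta^-})$, and note that $\bar\psi_\eta\ge\psi_\eta$. Using~\eqref{eq:sequential} and summing over continuations of $\eta$, we find
\begin{equation}
k\ge\sum_x\varphi(x)\sum_\eta\rho_\Gamma(\eta)\,\bar\psi_\eta(u)\,\EE[\psi_\eta(u)^2].\label{eq:lower}
\end{equation}

Now fix $w\in E$ and a backbone $\gamma:x\to w$. As the clusters of successive vertices of $\gamma$ are deleted, $\psi_\eta(w)$ decreases from at least $2\tau$ to $0$. The
decrements which begin at or above $\tau$ therefore sum to at least $\tau$. By~\eqref{eq:switch},
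$$\tau\le\sum_{\eta\subset\gamma}\EE\big[\ind(\psi_\eta(w)\ge\tau)\,G_\eta(w,u)\,\psi_\eta(u)\big].$$
Multiply by $\varphi(x)\rho_\Gamma(\gamma)$, and sum over $\gamma$, $x$ and $w$. With $E':=\{w\in E:\psi_\eta(w)\ge\tau\}$, this gives
$$2\tau^2|E|\le\sum_x\varphi(x)\sum_\eta\rho_\Gamma(\eta)\,\EE\Big[\psi_\eta(u)\sum_{w\in E'}G_{\Gamma-\bar\eta}(u,w)G_\eta(u,w)\Big].$$
By Cauchy-Schwarz and two applications of Lemma~\ref{lem:arm}, the inner sum is at most $4B\bar\psi_\eta(u)\psi_\eta(u)/\tau^2$. Comparison
with~\eqref{eq:lower} proves Part~(iii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:arm}]
Let $g:=G_{\Gamma'}(u,\cdot)\ind_{E'}$. The measure $\sum_yf(y)G_{\Gamma'}(u,y)\PP_{\Gamma'}^{uy,\emptyset}$ has total mass $\psi'(u)$. Under it,
$\sum_{v\in\bC\cap E'}g(v)/\psi'(v)$ has integral $\|g\|^2$ by~\eqref{eq:switch}. By~\eqref{eq:kac}, its square has integral at most
$$2\sum_{v,w\in E'}\frac{g(v)^2}{\psi'(v)}\,G_{\Gamma'}(v,w)\,g(w)\le\frac{2\sqrt B}\tau\|g\|^3.$$
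The result then follows from Cauchy-Schwarz.
\end{proof}

\section{Proof of Lemmas~\ref{lem:apriori} and~\ref{lem:hit}}
\label{sec:lemmas}
\subsection{Proof of Lemma~\ref{lem:apriori}}
We begin with Part~(iii). Deleting everything outside $Q_k(u)$ can only increase $\rho_\Gamma(\gamma)$. If short walks exist then $k\ge n^{10}$, and lowering $\beta$ by
$n^{10}k^{-2}$ reduces their weights by at most a constant factor. Their total weight is then $O(k^3e^{-cn^2})$ by~\eqref{eq:near}. Every other backbone from
$u$ visits at least $k^2/(5n^{10})$ vertices before reaching $\partial Q_k(u)$, so Markov's inequality gives~\eqref{eq:simon}.

Let $A(\beta)$ be the maximum of $|x-y|^2G_{Q_k(u)}(x,y)$. The Lebowitz inequality gives $A'\lesssim k^2A^2$. Since $k^2(\beta-\beta_c)\le n^{-5}$, we have $A\lesssim1$ on $J$.
Three applications of~\eqref{eq:simon} therefore give, for $y\notin Q_{3k}(x)$,
\begin{equation}
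G_\Gamma(x,y)\preceq k^{-4}\sum_{x'\in Q_{3k}(x)}G_\Gamma(x',y).\label{eq:mean}
\end{equation}

For Part~(i) it suffices to take $\Gamma=\TT$. The infrared bound holds on $\TT$ for every $\beta$, and bounds the right-hand side of~\eqref{eq:mean} by a multiple of
$k^{-2}+\|G_\TT\|/V$. Taking $k=\min(|x-y|/10,L/n^5)$, it remains to show $\|G_\TT\|\preceq L^2$. Let $m(\beta,h)$ be the mean spin on $\TT$. The GHS inequality
gives $\partial_\beta m\le8m\,\partial_hm$, and so
$$m(\beta,h)\le m\big(\beta_c,\,h+8(\beta-\beta_c)m(\beta,h)\big).$$
In a nonnegative field, the mean spin does not decrease on passing to a finite cover~\cite[Theorem D(ii)]{Watanabe}. The right-hand side is thus at most its value on $\ZZ^4$.
For $h=L^{-3}$, \eqref{eq:near} then gives $m\preceq1/L$. So the total spin $M_\TT$ satisfies $\log\av{e^{hM_\TT}}\preceq1$. Since
$\av{M_\TT^4}\le3\av{M_\TT^2}^2$, the Paley-Zygmund inequality yields $\av{M_\TT^2}\preceq L^6$, as required.

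For Part~(ii), let $\theta$ be any reflection of $\TT$ in coordinate hyperplanes of vertices, and let $Q:=\Gamma\cap\TT_+$. Enlarge $\Gamma$ by restoring everything outside
$\TT_+$, and define $\sC$ using only paths in $Q$. Switching along such paths remains valid. Given $\sC$, the current on $Q\setminus\sC$ is still a current on that graph.
Distinguishing whether or not $y\in\sC$, and whether or not $A$ meets $\sC$, we obtain
$$G_\Gamma(x,y)\le G_Q(x,y)+G_\TT(x,\theta y),\qquad\zeta_\Gamma(A)\ge\zeta_Q(A)\Big(1-\sum_{v\in A}G_\TT(v,\theta v)\Big).$$
We cut in this way along each of the eight faces of $Q_{2k}(u)$, and use Part~(i). This gives the first two bounds. The same argument on $\ZZ^4$ shows that, at $\beta_c$,
\begin{equation}
0\le G(x-y)-G_{Q_{2k}(u)}(x,y)\lesssim k^{-2},\qquad x,y\in Q_k(u).\label{eq:box}
\end{equation}
The last bound follows, since $\partial_\beta G_{Q_{2k}(u)}\preceq1$ on $J$ by Part~(i) and the Lebowitz inequality.\qed

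\subsection{Proof of Lemma~\ref{lem:hit}}
We need a gradient estimate which is insensitive to the graph far away. It is proved at the end of this section.
\begin{lemma}
\label{lem:gradient}
Suppose $\Gamma\subset\TT$ contains $Q_{3R}(u)$, and let $z\notin Q_{3R}(u)$. For every neighbour $u'$ of $u$,
$$|G_\Gamma(u,z)-G_\Gamma(u',z)|\preceq R^{-1/10}|u-z|^{-2}.$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:hit}]
Partition $\TT$ into boxes $\Delta$ with sides between $r/2$ and $r$, and let $\Delta^+$ be the $r$-neighbourhood of $\Delta$. Call $\Delta$ \emph{regular} if both $\Gamma$ and
$\Gamma'$ contain all edges within distance $4R$ of it. For regular $\Delta$ and nonempty $A\subset\Delta$, let $\vol(A):=\EE|\Cl(A)\cap\Delta^+|$, so that $\vol(A)\ge|A|$.

Up to a constant factor, $\vol(A)$ is the same in $\Gamma$ and $\Gamma'$. Indeed, the cluster of a vertex has radius above $r^{10}$ with probability $\preceq r^{-10}$. Each
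smaller cluster has comparable probability in the two graphs by Lemma~\ref{lem:apriori}(ii), since changing $\beta$ within $J$ alters the weights in a box of radius $2R$ by a
factor $1+o(1)$. Applying~\eqref{eq:half} with $z=w$, we therefore have
\begin{equation}
\vol(\gamma\cap\Delta)\lesssim\EE\big[|\bC\cap\Delta^+|\bigm|\gamma\big].\label{eq:volume}
\end{equation}

Let $z,w$ be at distance more than $4R$ from $\Delta$. Fix any $v\in\Delta^+$, and let $\Psi_z:=G_{\Gamma'}(v,z)+r^{-1}|v-z|^{-2}$. By Lemma~\ref{lem:gradient},
$G_{\Gamma'}(\cdot,z)$ is at most $\Psi_z$ on $\Delta^+$, and varies there by at most $r^{-15}\Psi_z$. We claim that
\begin{equation}
I_{\Gamma'}^A(z,w)\lesssim\Psi_z\Psi_w\,\vol(A)/b.\label{eq:cell}
\end{equation}

To prove this, fix $x\in A$, and under $\PP_{\Gamma'}^{xz,\emptyset}$ define
$$N:=b_r^{-1}\sum_{y\in\bC\cap Q_r(x)}G(y-x).$$
Note that $b_r\asymp b$ by~\eqref{eq:bubble}. We also have
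\begin{equation}
2\sum_{|y|,|y'|\le r}G(y)^2G(y-y')G(y')\le b_r^2+Cb_r.\label{eq:second}
\end{equation}
Indeed, if $|y'|\ge2|y|$ then $G(y-y')\le G(y')+C|y||y'|^{-3}$ by~\eqref{eq:G}, and the sum of $|y||y'|^{-5}$ over such $y'$ is $O(1)$. The sum of
$G(y-y')G(y')$ over $|y'|<2|y|$ is $O(1)$ as well. Now compute the first two moments of $N$ by~\eqref{eq:switch} and~\eqref{eq:kac}, using
Lemma~\ref{lem:apriori}(ii) and~\eqref{eq:second}. This gives
$$G_{\Gamma'}(x,z)\,\PP[N<1/2]\le4G_{\Gamma'}(x,z)\,\EE(1-N)^2\lesssim\Psi_z/b.$$

In the notation of~\eqref{eq:sequential}, take $x=x_k$ and $g_k:=G_k(x,\cdot)\ind_{Q_r(x)}$. In the graph $\Gamma'\setminus\Cl(x_1,\ldots,x_{k-1})$, let $f_z$ be the
weight of $\{N<1/2\}$. By conditioning on clusters, $\EE f_z\lesssim\Psi_z/b$. Since $1\le\ind(N<1/2)+2N$, it follows from~\eqref{eq:switch} and Cauchy-Schwarz that
$$G_k(x,z)\le\min\big(\Psi_z,\ f_z+2b_r^{-1/2}\|g_k\|\Psi_z\big).$$
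The same holds for $w$, and so $\EE\,G_k(x,z)G_k(x,w)\lesssim\Psi_z\Psi_w(1+\EE\|g_k\|^2)/b$. But~\eqref{eq:sequential}, applied with equal sources, gives
$\sum_k\EE\|g_k\|^2\le\vol(A)$. This proves~\eqref{eq:cell}.

To obtain~\eqref{eq:hit}, we take a union bound over the boxes $\Delta$, and combine~\eqref{eq:cell} with~\eqref{eq:volume}. For boxes which are not regular, and for sources
within distance $4R$ of $\Delta$, we use instead $I_{\Gamma'}^A(z,w)\le\sum_{v\in A}G_{\Gamma'}(z,v)G_{\Gamma'}(v,w)$. These terms, and those containing $r^{-1}$, are covered by $e$.

The left-hand side of~\eqref{eq:big} is the sum over $u$ of the probability that the cluster of $u$ is big and meets $\gamma$. Boxes at distance at least $2\ell'$ from $u$ are
treated as above, with $z=w=u$. It remains to bound, for $v\in\gamma$, the sum over $|u-v|\le3\ell'$ of the probability that $u$ and $v$ lie in the same big cluster.
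By Markov's inequality and~\eqref{eq:kac}, clusters with more than $\ell^2$ vertices contribute $\preceq(\ell'/\ell)^2=\omega^{-10}$. Any other big cluster contains two
vertices at distance more than $\ell\omega$. After switching, they are joined by a backbone with at most $4\ell^2$ steps. By Lemma~\ref{lem:apriori}(iii), this has probability at
most $L^{-50}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gradient}]
Let $\theta$ be the reflection exchanging $u$ and $u'$, and let $Q$ be a $\theta$-symmetric box of radius $R$ around them. We subdivide the edges of $Q$ which cross the
mirror, choosing couplings which preserve the law of the original spins. We then fold the current inside $Q$ only. Let $U$ be the set of vertices on the side of $u$ which are not
connected to the mirror.

Let $Y$ be a set of sources. Write $[E|E']_Y$ for the weight of the event $\{E\cup E'\subset U\}$, with sources $E\triangle\theta E'\triangle Y$. Conditioning on $U$, and on the
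current off $U\cup\theta U$, gives
\begin{equation}
[E|E']_Y=\sum_{U,A,A'}\nu_Y(U,A,A')\,\av{\sigma_E\sigma_A}_U\av{\sigma_{E'}\sigma_{A'}}_U,\label{eq:bracket}
\end{equation}
where $\nu_Y\ge0$ and $A,A'\subset\partial Q\cup Y\cup\theta Y$. Configurations in which $u$ or $x$ is connected to the mirror cancel by switching. Therefore
\begin{align}
G_\Gamma(u,z)-G_\Gamma(u',z)&=[u|\emptyset]_z-[\emptyset|u]_z,\nonumber\\
\av{(\sigma_u-\sigma_{\theta u})(\sigma_x-\sigma_{\theta x})\sigma_y\sigma_z}_\Gamma&=[ux|\emptyset]_{yz}+[\emptyset|ux]_{yz}-[u|x]_{yz}-[x|u]_{yz}.\label{eq:four}
\end{align}
We bound $[u|\emptyset]_z$; the term $[\emptyset|u]_z$ is treated identically.

Let $k:=R^{1/10}$ and $\Psi:=|u-z|^{-2}$. In~\eqref{eq:bracket}, apply~\eqref{eq:simon} first at $u$ with radius $k$, and then at the new source $x$ with radius $R/4$. Griffiths'
inequality gives $G_U(u,x)\av{\sigma_y\sigma_A}_U\le\av{\sigma_u\sigma_x\sigma_y\sigma_A}_U$, and so
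\begin{equation}
[u|\emptyset]_z\preceq\frac{k^2}R\Psi+\frac1{k^2R^2}\sum_{x\in Q_k(u)}\ \sum_{\sqrt R\le|y-u|\le R/2}|x-y|^{-2}\,[ux|\emptyset]_{yz}.\label{eq:arm}
\end{equation}
The first term accounts for $|y-u|<\sqrt R$.

For $x,y$ as in~\eqref{eq:arm}, the Lebowitz inequality factorises the left-hand side of~\eqref{eq:four} up to an error $\preceq\Psi/R$. By Lemma~\ref{lem:apriori}(ii)
and~\eqref{eq:G}, its absolute value is therefore $\preceq(|x-u|^{-3}+1/R)\Psi$. To bound $[u|x]_{yz}$, we apply~\eqref{eq:simon} with radius $k':=R^{1/3}$ to both factors
in~\eqref{eq:bracket}, and then use the Lebowitz inequality:
$$[u|x]_{yz}\preceq\frac1{k'^4}\sum_{w\in Q_{k'}(u)}\ \sum_{w'\in Q_{k'}(x)}\frac{\av{\sigma_w\sigma_{\theta w'}\sigma_y\sigma_z}_\Gamma}{|u-w|^2\,|x-w'|^2}\preceq R^{-2/3}\Psi.$$
The same holds for $[x|u]_{yz}$. It now follows from~\eqref{eq:four} that $[ux|\emptyset]_{yz}\preceq|x-u|^{-3}\Psi$. Inserting this into~\eqref{eq:arm} gives
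$[u|\emptyset]_z\preceq\Psi/k$, as required.
\end{proof}

\end{document}
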